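# Symplectic K-area: infinite on hypersurfaces of large degree, finite on uniruled manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Riemannian metric on a closed simply connected manifold has finite K-area. We show that Gromov's symplectic K-area can nevertheless be infinite on such a manifold. It is infinite for all smooth hypersurfaces of degree at least $3n^{4/3}$ in $\mathbb{CP}^{n+1}$, all complete intersection surfaces of general type, all K3 surfaces with irrational Kähler class, and an exotic $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$. In the other direction, we prove a sharp upper bound on every symplectically uniruled manifold, valid for Hamiltonian connections of any rank.

## 1. Introduction

### Definitions

Let $(X,g)$ be a closed connected oriented Riemannian $2n$-manifold. For a unitary connection with curvature $F$, put
$$\|R\|=\frac1{2\pi}\sup\|F(v,w)\|_{\rm op},$$
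the supremum being over orthonormal pairs $v,w$. Gromov's *K-area* $K(X,g)$ is the supremum of $\|R\|^{-1}$ over unitary connections on bundles with a nonzero Chern number [Gr]. The *symplectic K-area* is
$$K(X,\omega)=\sup_J K\big(X,\omega(\cdot,J\cdot)\big),$$
where $J$ ranges over the compatible almost complex structures. All these metrics have the same volume.

A *Hamiltonian connection* on a Hermitian bundle $E$ is a closed 2-form $\tau$ on the bundle of lines $P(E)$ that represents $c_1(\mathcal O(1))$ and restricts to the Fubini–Study form on each fibre. Its horizontal spaces are the $\tau$-orthogonals of the fibres. Its curvature $R(v,w)=-\tau(v^\sharp,w^\sharp)$, where $\sharp$ denotes horizontal lift, is a function on the fibre. Put $\|R\|=\sup|R(v,w)|$, again over orthonormal pairs.

Using these connections in the definition gives $K^{\rm Ham}(X,\omega)$. A unitary connection induces a Hamiltonian one of the same norm, so $K\le K^{\rm Ham}$. When $c_1(E)=0$, the form $\tau$ is the coupling form and $\|R\|$ is the Hofer-type norm of [Sa].

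### Previous results

Gromov [Gr] proved that $K(X,g)<\infty$ when $X$ is simply connected. He bounded the symplectic K-area of $\mathbb{CP}^n$ by restricting bundles to holomorphic spheres. Polterovich [Po] introduced Hamiltonian connections into the subject; see also Entov [En]. Savelyev [Sa] proved the bound $\|R\|\ge1$ for Hamiltonian connections over $\mathbb{CP}^n$, for bundles with a nonzero Chern class, $c_1=0$ and rank at least $n$. Recently Cheng [Ch] bounded the unitary K-area of smooth sphere bundles in terms of their fibres.

The basic question is which symplectic manifolds have finite K-area. The standard infinite examples, such as tori, come from the fundamental group, and there each individual metric already has infinite K-area. To my knowledge, no simply connected example was known.

### New results

**Theorem 1.** Let $Z\subset\mathbb{CP}^M$ be a connected smooth projective variety with any Kähler form $\Omega$. Let $X$ be a transverse intersection of $Z$ with hypersurfaces of degrees $d_1,\dots,d_k$, and suppose $n=\dim_{\mathbb C}X\ge2$. Assume that either

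* $\max_i d_i\ge 3n^{4/3}$, or
* $n=2$ and $\sum_i(d_i-1)\ge4$.

Then $K(X,\omega)=\infty$ for $\omega=\Omega|_X$ and for all symplectic forms sufficiently $C^\infty$-close to it.

For example, a quintic surface in $\mathbb{CP}^3$ has infinite symplectic K-area. Call a real cohomology class *irrational* if it is not a real multiple of a rational class.

**Theorem 2.** Let $X$ be an irreducible holomorphic symplectic manifold with $b_2\ge5$ that is deformation equivalent to one with a Lagrangian fibration over a projective base. Then $K(X,\omega)=\infty$ for every Kähler form $\omega$ with irrational class.

This covers K3 surfaces and all known deformation types.

**Theorem 3.** Suppose that a closed symplectic 4-manifold $M$ has a map of nonzero degree to $T^4$. Then every manifold obtained from $M$ by Luttinger surgeries on disjoint Lagrangian tori has infinite symplectic K-area.

**Theorem 4.** Suppose that $(X,\omega)$ is uniruled, meaning that some genus zero Gromov–Witten invariant $\langle \mathrm{pt},\gamma_2,\dots,\gamma_k\rangle_A$ with $A\ne0$ is nonzero. Then
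$$K(X,\omega)\le K^{\rm Ham}(X,\omega)\le\omega(A).$$
If moreover $\gamma_2=\mathrm{pt}$, then a bundle carrying a Hamiltonian connection with $\|R\|<1/\omega(A)$ for some compatible metric has vanishing rational Chern classes.

The bound is attained by $\mathcal O(1)$ on $\mathbb{CP}^n$. In that case Theorem 4 is Savelyev's K-area theorem without his hypotheses on the rank and on $c_1$.

**Corollary 5.**

1. Let $X$ be a smooth complete intersection surface in projective space, and let $\omega$ be the Fubini–Study form or a sufficiently close symplectic form. If $X$ is a K3 surface, assume that $[\omega]$ is irrational. Then $K(X,\omega)<\infty$ if and only if $X$ is a rational surface. The same holds for $K^{\rm Ham}$.
2. A smooth hypersurface of degree $d$ in $\mathbb{CP}^{n+1}$, $n\ge2$, has finite symplectic K-area for $d\le n+1$ and infinite symplectic K-area for $d\ge3n^{4/3}$.
3. There is a symplectic manifold homeomorphic to $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$ with infinite K-area. There is a closed simply connected smooth 8-manifold carrying one symplectic form of finite K-area and another of infinite K-area.

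Corollary 2.4 below also answers Savelyev's question [Sa] about metrics of fixed volume on $\mathbb{CP}^n$.

These results suggest that finite symplectic K-area characterizes uniruled manifolds. I do not prove this in general. In particular, K3 surfaces with rational class, and the intermediate degrees for $n\ge3$, are not settled here.

### Methods

The lower bounds start from Gromov–Lawson enlargeability [GL] and Gromov's push-forward of bundles under finite covers. We apply these to a small open subset of $X$ that carries a *complete* compatible metric. Completeness lets us switch off abelian holonomy at negligible cost in curvature. The bundle then extends over $X$, although the cover need not. The idea that a thin punctured torus can act as a large space comes from Guth [Gu].

The upper bound uses a homogeneous lift from $P(E)$ to $E$, as in Givental [Gi], and an equivariant finite-dimensional approximation, as in Furuta [Fu].

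## 2. A local criterion for large K-area

Let $U$ be a complete oriented Riemannian manifold of even dimension. Call $U$ *$\lambda$-large* if there exist

* a smooth Lipschitz map $f:U\to\mathbb R^l/\mathbb Z^l$, with $l\ge0$, and a finite-index subgroup $\Lambda\subset\mathbb Z^l$;
* a smooth $\lambda$-Lipschitz map $\varphi$ from the finite cover
$$\widetilde U=\{(x,y)\in U\times\mathbb R^l/\Lambda: f(x)=y \bmod \mathbb Z^l\}$$
to the unit sphere $S^{\dim U}$, which equals a base point $*$ outside a compact set and has nonzero degree.

**Lemma 2.1.** A $\lambda$-large manifold $U^{2n}$, $n\ge2$, carries a bundle with a unitary connection that has a parallel unitary frame outside a compact set and satisfies
$$\|R\|\le C_n\lambda^2,\qquad \int_U\mathrm{ch}_n\ne0.$$

*Proof.* Fix an $SU(r)$-bundle $\mathbb B\to S^{2n}$ with $\int\mathrm{ch}_n(\mathbb B)\neq0$, and a connection on it. Let $p:\widetilde U\to U$ be the covering and put $E=p_*\varphi^*\mathbb B$. Locally $E$ is a direct sum of pullbacks of $\mathbb B$. Hence $\|R\|\le C\lambda^2$, with $C$ depending only on $n$, and
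$$\int_U\mathrm{ch}_n(E)=\deg\varphi\int_{S^{2n}}\mathrm{ch}_n(\mathbb B)\neq0.$$

Outside a compact set $Q$, we have $E=\mathbb C^r\otimes p_*\mathbb C$. The bundle $p_*\mathbb C$ has a global unitary frame given, up to a constant factor, by the functions $e^{2\pi i\xi\cdot y}$. Here $\xi$ runs through representatives of the finite group $\Lambda^*/\mathbb Z^l$. In this frame the connection is diagonal, with entries
$$d+2\pi i\,\xi\cdot df.\tag{1}$$

By completeness, there are compactly supported smooth functions $\chi:U\to[0,1]$, equal to 1 near $Q$, with $\sup|d\chi|$ arbitrarily small. Outside $Q$, replace (1) by $d+2\pi i\chi\,\xi\cdot df$. The new curvature entries are $2\pi i\,d\chi\wedge\xi\cdot df$. They can be made arbitrarily small, because the finitely many forms $\xi\cdot df$ are bounded. Their squares vanish, so the form $\mathrm{ch}_n$ is unchanged. The frame is parallel outside the support of $\chi$. ∎

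Since $\det E\cong(\det p_*\mathbb C)^{\otimes r}$, the determinant of the frame at infinity extends to a trivialization of $\det E$. Thus the bundles we construct on closed manifolds have $c_1=0$. After adding trivial summands, they also meet the rank condition of [Sa].

**Lemma 2.2.**

(a) A once-punctured torus, with any area form, has a complete compatible metric that is $\lambda$-large for every $\lambda>0$.

(b) A closed torus $T^{2m}$, with any metric, is $\lambda$-large for every $\lambda>0$.

(c) The open disc $D(a)$ of area $a$ has a complete compatible metric that is $Ca^{-1/2}$-large, with $C$ universal.

(d) A product of $\lambda$-large manifolds is $C\lambda$-large, with $C$ depending only on the total dimension.

*Proof.* On a cylindrical end $[0,\infty)\times S^1$, write the area form as $h\,dt\wedge d\theta$. The metric $dt^2+h^2d\theta^2$ is complete and has this area form. Extend it to a metric with the prescribed area form on the whole surface. This gives complete compatible metrics in (a) and (c).

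For (c), take $l=0$, fix a compactly supported degree one map $D(1)\to S^2$, and rescale.

For (b), take $f=\mathrm{id}$, $\Lambda=N\mathbb Z^{2m}$ and $\varphi=\psi(y/N)$, where $\psi:T^{2m}\to S^{2m}$ is a fixed map of degree one and $N$ is large.

For (a), identify the surface with $T^2\setminus\{0\}$. Choose $f:T^2\to T^2$ of degree one and constant on a disc $\Delta$ about $0$. Then $f$ is Lipschitz for the complete metric. With $\Lambda=N\mathbb Z^2$, the map $\varphi_0=\psi(y/N)$ is $O(1/N)$-Lipschitz. It is constant on each of the $N^2$ ends lying over $\Delta\setminus\{0\}$, and it has degree one once the punctures are filled in.

For each end, choose a geodesic $\gamma:[0,1]\to S^2$ of length at most $\pi$ from this constant value to $*$. On that end, replace $\varphi_0$ by $\gamma(1-\chi)$. Here $\chi$ is a compactly supported cutoff on the punctured torus, equal to 1 near $T^2\setminus\Delta$, with $|d\chi|\le1/N$. The resulting map is compactly supported and $O(1/N)$-Lipschitz. On the filled-in surface it is homotopic to $\varphi_0$, so it has degree one.

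For (d), take the product of the covers and of the maps. Compose with a fixed smooth degree one map from the product of spheres to a sphere that takes the value $*$ whenever some coordinate equals $*$. ∎

A *handle* will mean a compact surface of genus one with one boundary circle, equipped with an area form. Its area may be arbitrarily small.

**Proposition 2.3.** Let $(X^{2n},\omega)$ be closed, with $n\ge2$.

(a) If the product of a symplectic torus with copies of $D(a)$, of total dimension $2n$, embeds symplectically in $X$, then $K(X,\omega)\ge\kappa_na$. The constant $\kappa_n>0$ depends only on $n$.

(b) If a product of $n$ handles embeds symplectically in $X$, then $K(X,\omega')=\infty$ for all $\omega'$ in a $C^\infty$-neighbourhood of $\omega$.

*Proof.* Suppose that an open set $U\subset X$ has a complete compatible $\lambda$-large metric. Extend the bundle of Lemma 2.1 trivially over $X$. Choose a compatible almost complex structure on $X$ that agrees with the one on $U$ near the compact support of the curvature. This gives $K(X,\omega)\ge(C_n\lambda^2)^{-1}$. Together with Lemma 2.2, it proves (a), and (b) for $\omega'=\omega$.

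For nearby $\omega'$, remove a closed boundary collar from each handle. Let $(U,g)$ be the product of the resulting open surfaces, with the metrics of Lemma 2.2(a). By the Künneth formula, $H^2$ of the product of handles is spanned by finitely many forms $\alpha\wedge\alpha'$, where $\alpha$ and $\alpha'$ are closed, compactly supported 1-forms on two different factors of $U$. These 2-forms are $g$-bounded.

On the product of handles, write $\omega'=\omega+\zeta+d\eta$, where $\zeta$ is a small linear combination of these forms and $\eta$ is small. Moser's argument embeds $(U,\omega+\zeta)$ in $(X,\omega')$. Since $|\zeta|_g$ is uniformly small, polar decomposition gives a metric compatible with $\omega+\zeta$ that lies between $g/2$ and $2g$. It is complete and $\lambda$-large for every $\lambda$, so the first paragraph applies. ∎

**Corollary 2.4.** Every closed oriented manifold of dimension $2n\ge4$ has Riemannian metrics of any prescribed volume and arbitrarily large K-area.

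*Proof.* The manifold $U=T^{2n-2}\times D(a)$ embeds smoothly in a ball. Choose $a$ large, and then choose the symplectic form on the torus so small that $U$ has less than the prescribed volume. Apply Lemmas 2.1 and 2.2. Keep the metric near the support of the curvature, and extend it to a metric of the prescribed total volume. ∎

## 3. Proof of Theorem 1

By Proposition 2.3(b), it suffices to embed a product of $n$ handles in $X$.

We use symplectic parallel transport in the following form. Let $s_t$ be a smooth path of holomorphic sections of a vector bundle over a Kähler manifold.

**(PT)** If $s_0$ vanishes transversely along a compact set $Q\subset s_0^{-1}(0)$, then for small $t$ a neighbourhood of $Q$ in $s_0^{-1}(0)$ embeds symplectically in the transverse part of $s_t^{-1}(0)$. If the ambient manifold is compact and every $s_t$ is transverse to zero, then all the zero sets are symplectomorphic.

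To see this, pull the Kähler form back to $\{(z,t):s_t(z)=0\}$ and flow along its kernel.

### Affine models

Call $(d_1,\dots,d_k)$ *$n$-good* if there are polynomials $P_i$ on $\mathbb C^{n+k}$ with $\deg P_i\le d_i$, and a smooth strictly plurisubharmonic function $\phi$ on $\mathbb C^{n+k}$, such that a product of $n$ handles embeds symplectically in the transverse part of
$$\big(\{P_1=\dots=P_k=0\},\ dd^c\phi\big).$$
Goodness is preserved by increasing a degree. It is also preserved by appending a degree: add a variable $z$ and the equation $z=0$.

**Lemma 3.1.** If $d\ge3n^{4/3}$, then $(d)$ is $n$-good.

*Proof.* Take a rooted binary tree with $n$ internal vertices and $n+1$ leaves. Assign a complex variable $z_v$ to each of the $2n$ non-root vertices, and put $z_{\rm root}=0$. For each internal vertex $v$, with ordered children $v',v''$, impose
$$z_{v'}^2-z_{v''}^3-1=t\,z_v.\tag{2}$$

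At $t=0$, these equations involve disjoint pairs of variables. They cut out, transversely, a product of $n$ smooth affine cubics in $\mathbb C^{2n}$, and the standard symplectic form restricts to a product form. Each cubic contains a handle. By (PT), the solution set contains a product of $n$ handles for some small $t>0$. Fix such a $t$.

The equations at the non-root vertices now express every $z_v$ as a polynomial in the leaf variables. They therefore define a graph over $\mathbb C^{n+1}$, on which $\phi=\sum|z_v|^2$ is strictly plurisubharmonic. The root equation becomes a polynomial in the leaf variables. Its degree is at most the weight $\delta_{\rm root}$ of the tree, defined by
$$\delta_{\rm leaf}=1,\qquad \delta_v=\max(2\delta_{v'},3\delta_{v''}).$$

For real $d\ge1$, let $L(d)$ be the largest number of leaves of a tree of weight at most $d$. Then $L(d)=1$ for $d<3$, and $L(d)\ge L(d/2)+L(d/3)$ for $d\ge3$. Since $2^{-3/4}+3^{-3/4}>1$, induction gives
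$$L(d)>(d/3)^{3/4}.$$
For $d\ge3n^{4/3}$ we get $L(d)\ge n+1$. Deleting pairs of sibling leaves does not increase the weight, so there is a tree of weight at most $d$ with exactly $n+1$ leaves. ∎

**Lemma 3.2.** If $\sum(d_i-1)\ge4$, then $(d_1,\dots,d_k)$ is 2-good.

*Proof.* It suffices to treat the five multidegrees corresponding to the partitions of 4.

*Case $(5)$.* For $n=2$, the system (2) can be taken to be
$$x^2-y^3-1=tu,\qquad u^2=w^3+1.$$
Eliminating $u$ gives
$$(x^2-y^3-1)^2-t^2(w^3+1)=0.$$
Apply the polynomial automorphism of $\mathbb C^3$ given by $w=z+t^{-2/3}y^2$, and pull back $\phi$. The two terms $y^6$ cancel, and the equation has degree five.

*Case $(4,2)$.* Use the equations
$$s=y^2,\qquad x^2-s^2-1=tu,\qquad u^2=w^3+1.$$
At $t=0$ they define a product of two smooth affine curves of genus one. Apply (PT) and eliminate $u$. This leaves a quadric and a quartic in $\mathbb C^4$.

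*Cases $(3,3)$, $(3,2,2)$, $(2,2,2,2)$.* Take a product of two copies of the curve $x^2=y^3+1$. Present each copy either as a plane cubic or by the two quadrics $s=y^2$ and $x^2=ys+1$. ∎

### Inserting a model into $Z$

By the two lemmas, the multidegree in Theorem 1 is $n$-good. Let $P_i$ and $\phi$ be as in the definition, and let $Q\subset\mathbb C^{n+k}$ be the embedded product of handles.

Choose linear forms $s_0,\dots,s_{n+k}$ such that the functions $z_j=s_j/s_0$ are local coordinates on $Z$ centred at a point. On a small coordinate ball $O$, write $\Omega=dd^c\psi$. After subtracting pluriharmonic Taylor terms and shrinking $O$, we have $\psi(0)=0$ and $\psi\ge c|z|^2$ for some $c>0$. Choose $0<a<b$ with $\{\psi\le b\}$ compact in $O$. Then choose $\eta>0$ with $\eta Q\subset\{\psi<a\}$.

Let $\gamma$ be a smooth convex function that is constant on $(-\infty,a]$, has positive derivative on $(a,\infty)$, and is the identity on $[b,\infty)$. Let $\rho\in C_c^\infty(O)$ equal 1 near $\{\psi\le a\}$. Put
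$$\Omega'=dd^c\big(\gamma(\psi)+\varepsilon\rho\,\phi(z/\eta)\big)\quad\text{on }O,$$
and $\Omega'=\Omega$ elsewhere. The form $dd^c\gamma(\psi)$ is semipositive, and it is positive where $\psi>a$. Hence, for small $\varepsilon>0$, the form $\Omega'$ is Kähler. It is cohomologous to $\Omega$ and equals $\varepsilon\,dd^c\phi(z/\eta)$ near $\eta Q$.

The expressions $s_0^{d_i}P_i(z/\eta)$ are homogeneous polynomials of degrees $d_i$. With respect to $\Omega'$, the transverse part of their common zero set in $Z$ contains a product of handles, with rescaled areas.

By Bertini's theorem, the tuples of polynomials of these degrees that cut $Z$ transversely form a nonempty Zariski open set. This set is dense and connected. Perturb our tuple into it along a generic line. By (PT), the resulting transverse intersection contains a product of $n$ handles, and then so does every transverse intersection. In particular $(X,\Omega'|_X)$ does.

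Finally, $\Omega|_X$ and $\Omega'|_X$ are cohomologous Kähler forms. By Moser's theorem they are symplectomorphic. ∎

## 4. Proof of Theorem 2

We use the following result of Entov and Verbitsky [EV, Theorem 9.2], and their method of combining it with semicontinuity.

> Let $\omega$ be a hyperkähler form of maximal holonomy, with volume one and irrational class. Then the closure of its orbit under orientation-preserving diffeomorphisms contains the connected component of $\omega$ in the space of hyperkähler forms of volume one.

The invariant $K$ is lower semicontinuous in the symplectic form. Indeed, if $\omega_j\to\omega'$ and $g$ is compatible with $\omega'$, polar decomposition gives $\omega_j$-compatible metrics converging to $g$.

By the theorems of Yau and Moser, every Kähler form in question is isotopic to a hyperkähler form. Let $X_0$ be a deformation of $X$ with a Lagrangian fibration $\pi:X_0\to P$. The deformation gives a path of hyperkähler forms, so density and semicontinuity yield
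$$K(X,\omega)\ge K(X_0,\omega')\tag{3}$$
for every Kähler form $\omega'$ on $X_0$ with the same volume as $\omega$.

Write $\dim_{\mathbb C}X=2m$. Fix a Kähler form $\omega_0$ on $X_0$, let $\sigma$ be a Fubini–Study form on $P$, and put $\omega_t=\omega_0+t\pi^*\sigma$. Choose a small Darboux ball $O$ in the smooth locus of $P$, with $\pi$ a submersion over its closure. The fibres over $O$ are tori.

Parallel transport for $\omega_0$ along rays identifies $\pi^{-1}(O)$ with $T\times O$, where $T$ is the central fibre. The radial homotopy formula gives $\omega_0=\omega_T+d\eta$. The form $\eta$ vanishes on vectors tangent to the fibres, because the radial direction is $\omega_0$-orthogonal to them.

Consider the forms
$$\Omega_s=\omega_T+s\,d\eta+t\sigma,\qquad 0\le s\le1.$$
Each restricts to $\omega_T$ on the fibres. The $\Omega_s$-orthogonals of the fibres do not depend on $t$, and on them $\Omega_s=t\sigma+O(1)$. Thus $\Omega_s$ is symplectic for large $t$. The Moser field, defined by $\iota_Y\Omega_s=-\eta$, lies in these orthogonals and has size $O(1/t)$. Its flow embeds $(T\times\frac12O,\ \omega_T+t\sigma)$ symplectically in $(X_0,\omega_t)$.

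This domain contains $T\times D(ct)^m$ for a fixed $c>0$. By Proposition 2.3(a), $K(X_0,\omega_t)\ge c't$ for a fixed $c'>0$. On the other hand $\int\omega_t^{2m}=O(t^m)$, because $\dim_{\mathbb C}P=m$.

K-area scales linearly with the symplectic form. After rescaling $\omega_t$ to the volume of $\omega$, its K-area is therefore at least a positive constant times $t^{1/2}$. Let $t\to\infty$ in (3). ∎

Usher [Us] found a related effect of irrational forms on the Hofer–Zehnder capacity.

## 5. Proof of Theorem 3

Each Lagrangian torus has a Weinstein neighbourhood $T^2\times\{|p|<3\delta\}$ with coordinates $(q,p)$, and we take these neighbourhoods disjoint. Luttinger surgery removes a piece $T^2\times D\subset\{|p|<\delta\}$ and reglues it. The gluing map is a symplectomorphism of a boundary collar of the form
$$(q,p)\mapsto(q+\theta(p),p),$$
where $\theta$ takes values in $T^2$ [ADK].

Homotope the given map $f:M\to T^4$ so that, on each region $\{|p|\le2\delta\}$, it has the form $f(q,p)=\ell(q)$ for a homomorphism $\ell:T^2\to T^4$. Fix a compatible metric on $M$. Form the cover $\widetilde M$ as in §2, with $\Lambda=N\mathbb Z^4$. The map $\varphi_0=\psi(y/N):\widetilde M\to S^4$ has degree $\deg f$ and is $O(1/N)$-Lipschitz.

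*Making the bundle flat near the tori.* On each component of the preimage of $\{|p|\le2\delta\}$, the map $y/N$ is independent of $p$ and takes values in one translate of the subtorus $\ell(T^2)$. The restrictions of $\psi$ to these translates are null-homotopic, since they have dimension at most two. The translates form a compact family, so we can choose null-homotopies with uniformly bounded first derivatives.

Run these homotopies as $|p|$ decreases from $2\delta$ to $\delta$. We obtain a map $\varphi$, homotopic to $\varphi_0$, that equals $*$ over $\{|p|\le\delta\}$. In the transition region, $d\varphi$ is $O(1)$, and its restriction to $\ker d|p|$ is $O(1/N)$. Every 2-plane meets this kernel in at least a line, so $\varphi$ multiplies areas by at most $O(1/N)$.

The push-forward of $\varphi^*\mathbb B$ to $M$ therefore has $\|R\|=O(1/N)$ and $\int\mathrm{ch}_2\ne0$. Over $\{|p|\le\delta\}$ it is trivialized, with diagonal connection forms $2\pi i\,\xi\cdot\ell(dq)$ as in (1).

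*Extending across the surgery.* In the coordinates of a reglued piece, these forms read $2\pi i\,\xi\cdot\ell(dq+d\theta)$ near the boundary. Extend them over the piece as
$$2\pi i\,\xi\cdot\ell\big(dq+\rho(p)\,d\theta\big),$$
where $\rho$ is supported in the collar and equals 1 near the boundary. The added curvature is a multiple of $dp_1\wedge dp_2$, so it contributes nothing to $\mathrm{ch}_2$. Its support is disjoint from that of the original curvature.

Near the support of the original curvature, keep the original metric. Near the support of the added curvature, use the compatible metric $\mu^2|dp|^2+\mu^{-2}|dq|^2$. Extend these to a compatible metric on the surgered manifold. For fixed $N$, the added curvature has norm $O(\mu^{-2})$. Choosing first $N$ and then $\mu$ large proves the theorem. ∎

## 6. Proof of Theorem 4

Fix a compatible $J$ and a Hamiltonian connection $\tau$ on a rank $r$ bundle $E$, with
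$$\|R\|\,\omega(A)<1.\tag{4}$$

### A homogeneous Cauchy–Riemann equation

The complement of the zero section in $E$ is the $\mathbb C^*$-bundle of $\mathcal O(-1)\to P(E)$. Using any connection on $\mathcal O(-1)$, lift the horizontal distribution of $\tau$ to a $\mathbb C^*$-invariant horizontal distribution on $E\setminus0$.

Compare this with a fixed unitary connection $\nabla$ on $E$. The new covariant derivative has the form $\nabla_vs+b(v,s)$. Here $b$ is real linear in $v$, is continuous, and satisfies $b(v,\lambda e)=\lambda b(v,e)$ for $\lambda\in\mathbb C$. Let $\beta(e)\in\Lambda^{0,1}T^*X\otimes E$ be the $(0,1)$-part of $b(\cdot,e)$.

Let $u:C\to X$ be a genus zero stable $J$-holomorphic map in class $A$. Let $\bar\partial$ be the Cauchy–Riemann operator of $u^*\nabla$. Its domain consists of continuous sections of $u^*E$ that are $W^{1,q}$ on each component, for a fixed $q>2$. Consider the equation
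$$\bar\partial s+\beta(s)\circ du=0.\tag{5}$$

**Lemma 6.1.** A solution of (5) that vanishes somewhere vanishes identically.

*Proof.* Work on a component on which $s\not\equiv0$. Since $|\beta(s)|\le \mathrm{const}\cdot|s|$, the section $s$ solves a complex linear Cauchy–Riemann equation with a bounded zero-order coefficient. By the Carleman similarity principle [MS, §2.3], locally $s=\Phi h$, with $\Phi$ invertible of class $W^{1,q}$ and $h$ holomorphic.

Thus the zeros of $s$ are isolated, and $\sigma=[s]$ extends to a $W^{1,q}$ lift of $u$ to $P(E)$. As a section of $\sigma^*\mathcal O(-1)$, the section $s$ has only zeros of positive index. Their total index is $-\int\sigma^*\tau$.

By (5), the vertical part of $d\sigma$ is complex linear, so it contributes nonnegatively to $\sigma^*\tau$. Hence $\sigma^*\tau\ge-\|R\|\,u^*\omega$. By (4), the total index of the zeros is less than 1, so there are none.

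On each component, therefore, $s$ is either nowhere zero or identically zero. The lemma follows because $C$ is connected. ∎

### Families of stable maps

A *family* over a compact metrizable space $B$ consists of the following data:

* a proper map $\mathcal C\to B$, locally pulled back from holomorphic families of connected nodal curves of genus zero;
* two marked sections $p_1,p_2$;
* a continuous map $u:\mathcal C\to X$ that is $J$-holomorphic of class $A$ on each fibre $C_b$.

Topologize the set of pairs $(b,s)$, where $s$ is a continuous section of $u^*E$ over $C_b$, by Hausdorff convergence of graphs. Write $\|s\|$ for the supremum norm.

**Lemma 6.2.** For each $M>0$, the set of pairs with $\|s\|\le1$ and $|\bar\partial s|\le M|du|$ almost everywhere is compact.

*Proof.* Take a sequence $(b_j,s_j)$ in this set, with $b_j\to b$. Away from the nodes of $C_b$, the curves and the maps converge smoothly. By interior elliptic estimates, a subsequence of $s_j$ converges there, locally uniformly, to a section $s$ satisfying the same inequalities. Since $s$ and $\bar\partial s$ are bounded, $s$ extends in $W^{1,q}$ over each branch of each node.

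It remains to control $s_j$ near a node. Trivialize $E$ near the image of the node. The ordinary Cauchy–Riemann operator then satisfies $|\bar\partial_0s_j|\le M'|du_j|$. If the node persists in $C_{b_j}$, interior estimates apply on both branches.

Otherwise the node is replaced by a neck $[-T_j,T_j]\times S^1$, with $T_j\to\infty$, whose image lies in a small ball. The standard estimate for long holomorphic cylinders [MS, §4.7] gives
$$|du_j(t,\theta)|\le Ce^{-\mu(T_j-|t|)},$$
with $C,\mu>0$ independent of $j$.

Let $N_L$ be the subcylinder $|t|\le T_j-L$. Convolve $1_{N_L}\bar\partial_0s_j$ with the Cauchy kernel $\frac1{2\pi}\coth(z/2)$ of the cylinder, which is locally integrable and bounded away from its pole. The result $g_j$ satisfies $|g_j|\le C'e^{-\mu L}$.

The function $s_j-g_j$ is holomorphic and uniformly bounded on $N_L$. By its Laurent expansion, it is within $C''e^{-L}$ of a constant on $N_{2L}$. So the oscillation of $s_j$ on $N_{2L}$ tends to zero as $L\to\infty$, uniformly in $j$. It follows that the two branch values of $s$ agree and that the graphs converge. ∎

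**Proposition 6.3.** Under (4), every family satisfies
$$c\big((u\circ p_1)^*E\big)=c\big((u\circ p_2)^*E\big)\quad\text{in }\check H^*(B;\mathbb Z).$$

*Proof.* We may assume $B\neq\emptyset$. Put $M=1+\max_{|e|\le1}|\beta(e)|$. Let $\mathcal K$ be the compact set of pairs with $\|s\|=1$ and $|\bar\partial s|\le M|du|$.

*Step 1: a uniform gap.* There is $\delta\in(0,1]$ such that no $(b,s)\in\mathcal K$ vanishing at $p_1$ or $p_2$ satisfies
$$|\bar\partial s+\beta(s)\circ du|\le\delta|du|.\tag{6}$$
Otherwise, a limit as $\delta\to0$ would contradict Lemma 6.1.

*Step 2: approximating the nonlinear term.* Let $\Gamma$ be the space of continuous sections of $u^*(\Lambda^{0,1}T^*X\otimes E)$ over $\mathcal C$. For each $(b,s)\in\mathcal K$, the section $\beta(s)$ over $C_b$ extends to an element of $\Gamma$. By compactness, there are finitely many $w_j\in\Gamma$ such that the open sets
$$\{(b,s):\|s\|=1,\ \|w_j|_{C_b}-\beta(s)\|<\delta\}$$
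cover $\mathcal K$.

Choose continuous functions $\rho_j\ge0$ supported in these sets, with $\sum\rho_j\le1$ everywhere and $\sum\rho_j=1$ on $\mathcal K$. For $\|s\|=1$, define
$$\nu(b,s)=\int_{S^1}\lambda^{-1}\sum_j\rho_j(b,\lambda s)\,w_j\ d\lambda,$$
using normalized Haar measure. Extend $\nu$ to all $s$ by positive homogeneity.

Then $\nu$ is continuous, takes values in a finite-dimensional complex subspace $W\subset\Gamma$, and satisfies $\nu(b,\lambda s)=\lambda\nu(b,s)$ for $\lambda\in\mathbb C$. Moreover,
$$\|\nu(b,s)|_{C_b}\|\le M\|s\|\ \text{ always},\qquad \|\nu(b,s)|_{C_b}-\beta(s)\|\le\delta\ \text{ on }\mathcal K.\tag{7}$$

*Step 3: kernel bundles.* Define
$$V_b=\{(s,w):w\in W,\ \bar\partial s+w\circ du=0\},\qquad V^i_b=\{(s,w)\in V_b:s(p_i)=0\}.$$

Near a point $b_0$, choose finitely many local sections $q_j$ of $\mathcal C\to B$ such that $(s,w)\mapsto((s(q_j))_j,w)$ is injective on $V_{b_0}$. By Lemma 6.2, over a neighbourhood of $b_0$ this map embeds $V$ as a closed subset of a trivial vector bundle, linearly on each fibre. Consequently $\dim V_b$ is upper semicontinuous, and $V$ is a vector bundle if this dimension is constant. The same holds for $V^i$.

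We claim that, after enlarging $W$, the operator $(s,w)\mapsto\bar\partial s+w\circ du$, restricted to sections with $s(p_i)=0$, is surjective for all $b$ and for $i=1,2$.

Fix $b$ and $i$. The components of $C_b$ on which $u$ is constant form disjoint trees of spheres, and the bundle is trivial over each tree. On these trees we can solve any inhomogeneous $\bar\partial$-equation, with $s(p_i)=0$ if $p_i$ lies on one of them. The cokernel is therefore spanned by forms supported on the nonconstant components.

On those components $du$ has finitely many zeros, so the forms $w\circ du$, $w\in\Gamma$, are dense in $L^q$. Finitely many of them span the cokernel. Surjectivity then persists near $b$, because the index is constant and the kernel dimension is upper semicontinuous. Compactness of $B$ proves the claim.

Put $m=\dim W$ and $d=c_1(E)(A)$. By Riemann–Roch, $V$ and $V^i$ are vector bundles of ranks $m+d+r$ and $m+d$. Evaluation at $p_i$ therefore gives exact sequences
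$$0\to V^i\to V\to(u\circ p_i)^*E\to0.\tag{8}$$

*Step 4: a Borsuk–Ulam argument.* Define $\Psi:V^i\to W$ by $\Psi(s,w)=w-\nu(b,s)$. We claim that $\Psi$ vanishes only on the zero section.

Suppose $\Psi(s,w)=0$. If $s=0$, then $w=0$. Otherwise rescale so that $\|s\|=1$. The first inequality in (7) shows that $(b,s)\in\mathcal K$. The second then gives (6), contradicting Step 1.

Since $\Psi$ is complex homogeneous, it defines a nowhere vanishing section of $\mathcal O(1)\otimes W$ over $P(V^i)$. Hence $h^m=0$, where $h=c_1(\mathcal O(1))$.

By the projective bundle theorem, $1,h,\dots,h^{m+d-1}$ is a basis of $\check H^*(P(V^i))$ over $\check H^*(B)$. Thus $d\le0$. The conjugate bundle $\bar E$ carries the Hamiltonian connection $-\tau$, which has the same curvature norm. The same argument for $\bar E$ gives $d\ge0$.

So $V^i$ has rank $m$, and the projective bundle relation reads
$$h^m+c_1(V^i)h^{m-1}+\dots+c_m(V^i)=0.$$
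As $h^m=0$, we conclude that $c(V^i)=1$. By (8), $c((u\circ p_i)^*E)=c(V)$ for both values of $i$. ∎

### Conclusion of the proof

We use the following facts from the construction of Gromov–Witten invariants by global Kuranishi charts [HS, Hi].

* The moduli space $\overline{\mathcal M}=\overline{\mathcal M}_{0,k}(X,A;J)$ is a quotient $Y/G$. Here $Y$ is compact and metrizable, $G$ is a compact Lie group acting with finite stabilizers, and $Y$ carries a $G$-equivariant family of stable maps.
* The invariant $\langle\gamma_1,\dots,\gamma_k\rangle_A$ is the value on $\prod\mathrm{ev}_i^*\gamma_i$ of a linear functional on $\check H^*(\overline{\mathcal M};\mathbb Q)$.
* The divisor and fundamental class axioms hold.

By the divisor axiom we may assume $k\ge4$. Let $S$ be a compact, highly connected manifold with a free $G$-action, and put $B=Y\times_GS$. The fibres of $B\to\overline{\mathcal M}$ are quotients of $S$ by finite groups. By the Vietoris–Begle theorem, the pullback on rational Čech cohomology is injective in degrees at most $2n$.

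Proposition 6.3, applied over $B$, now gives $\mathrm{ev}_1^*c=\mathrm{ev}_2^*c$ in $\check H^*(\overline{\mathcal M};\mathbb Q)$ for every polynomial $c$ in the Chern classes of $E$. If $c$ has degree $2n$, the fundamental class axiom yields
$$\Big(\int_Xc\Big)\langle\mathrm{pt},\gamma_2,\dots,\gamma_k\rangle_A=\langle c,\gamma_2,\dots,\gamma_k\rangle_A=\langle1,c\gamma_2,\dots,\gamma_k\rangle_A=0.$$
So (4) forces all Chern numbers to vanish. This proves $K^{\rm Ham}(X,\omega)\le\omega(A)$.

Finally, suppose that $\gamma_2=\mathrm{pt}$ and that $c=c_j(E)$ is rationally nonzero for some $j>0$. Choose $\gamma$ with $c\gamma=\mathrm{pt}$. Then
$$\langle\mathrm{pt},\mathrm{pt},\gamma_3,\dots\rangle_A=\langle\gamma,c\cdot\mathrm{pt},\gamma_3,\dots\rangle_A=0,$$
a contradiction. ∎

## 7. Proof of Corollary 5

By a theorem of Kollár and Ruan [Ko, Ru], a smooth projective variety covered by rational curves is uniruled in the sense of Theorem 4. This property is invariant under deformation of the symplectic form.

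(1) By adjunction, a complete intersection surface is rational if $\sum(d_i-1)\le2$, is a K3 surface if the sum is 3, and is of general type otherwise. Apply Theorems 4, 2 and 1 respectively. In the K3 case we use that symplectic forms near a Kähler form are again of Kähler type [AV].

(2) A hypersurface of degree $d\le n+1$ is Fano, hence covered by rational curves. Apply Theorems 4 and 1.

(3) Fintushel, Park and Stern [FPS] construct a symplectic manifold $X'$ homeomorphic to $X_0=\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$ by six Luttinger surgeries on disjoint tori in $\mathrm{Sym}^2\Sigma_3$, where $\Sigma_3$ is a curve of genus three. The Abel–Jacobi map of $\mathrm{Sym}^2\Sigma_3$ is generically an immersion, so the square of a flat Kähler form pulls back to a class with positive integral. Hence some product of four integral classes of degree one is nonzero. These classes define a map of nonzero degree to $T^4$, and Theorem 3 gives $K(X')=\infty$.

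Let $Q$ be a quintic surface. The bundles we constructed on $X'$ and on $Q$ have $\int\mathrm{ch}_2\ne0$. Their external tensor products have $\int\mathrm{ch}_4\neq0$ and arbitrarily small curvature, so $K(X'\times Q)=\infty$. On the other hand $X_0\times Q$ is uniruled, so its K-area is finite.

By Wall's theorem [Wa], $X'$ and $X_0$ are h-cobordant. The h-cobordism theorem then shows that $X'\times Q$ and $X_0\times Q$ are diffeomorphic. ∎
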